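# The generic Torelli theorem for I-surfaces, H-surfaces and Horikawa surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the period map of I-surfaces ($K^2=1$, $p_g=2$) has degree one onto its image. We prove the same for H-surfaces ($K^2=p_g=2$) and for every component of the moduli space of surfaces on the Noether line $K^2=2p_g-4$. In each case a very general surface is determined by its rational Hodge structure, even without the polarization. The key observation is that the second fundamental form of the period map is a sum of cubes, one for each node in a pencil of canonical curves.

## 1. Introduction

We work over $\mathbb C$ and regard points of Gieseker's moduli space as smooth minimal surfaces.

An *I-surface* is a minimal surface of general type with $K^2=1$ and $p_g=2$. These surfaces have an irreducible moduli space of dimension 28 [H2]. By an *H-surface* we mean a surface in the 26-dimensional component whose general member is a complete intersection $X_{4,6}\subset\mathbb P(1,1,2,2,3)$. Green, Griffiths, Laza and Robles [GGLR] took these two classes as test cases for studying moduli through a period map with non-Hermitian target. The stable degenerations of I-surfaces have since been studied in detail, for example in [FPR], [GPSZ] and [RT]. A basic question behind this programme is whether the periods determine the surface.

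To our knowledge, the best previous results are the following.

* Local Torelli holds for I-surfaces, and generically for H-surfaces ([U], [GGLR]).
* Pearlstein and Zhang [PZ] proved generic Torelli for a 16-dimensional family of I-surfaces that are bidouble planes, using the Hodge structure together with the $(\mathbb Z/2)^2$-action.
* Friedman and Griffiths [FG] set out a degeneration strategy for the Torelli problem for I-surfaces and proved a Torelli theorem for one boundary stratum. They left open the properness needed to pass to smooth surfaces.
* M.-H. Saito [Sa] and Donagi–Tu [DT] extended Donagi's first-order method [D] to classes of weighted hypersurfaces. That method cannot work for I-surfaces (Remark 4.3).

**Theorem A.** *Let $\mathcal M$ be one of the following:*

* *(I) the moduli space of I-surfaces;*
* *(H) the moduli space of H-surfaces;*
* *(N) any irreducible component of the moduli space of minimal surfaces of general type with $K^2=2p_g-4$.*

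*Then:*

1. *If $X\in\mathcal M$ is very general, $X'\in\mathcal M$ is arbitrary, and $H^2(X,\mathbb Q)\cong H^2(X',\mathbb Q)$ as Hodge structures, then $X\cong X'$.*
2. *There is a dense Zariski open set $\mathcal M^\circ\subset\mathcal M$ with the following property. If $X\in\mathcal M^\circ$, $X'\in\mathcal M$, and the primitive lattices $K_X^\perp$ and $K_{X'}^\perp$ are Hodge isometric, then $X\cong X'$. In particular, the period map has degree one onto its image.*

Case (N) includes two families of double planes, which are accessible to first-order methods. We claim no novelty for these two.

For I-surfaces we also prove a reconstruction theorem with no genericity assumption. Let $\mathcal P_X:\operatorname{Def}(X)\to \operatorname{Gr}(2,H^2(X,\mathbb C))$ be the local period map.

**Theorem B.** *Let $X,X'$ be I-surfaces with ample canonical bundle. Suppose there are an isomorphism of germs $\phi:\operatorname{Def}(X)\to\operatorname{Def}(X')$ and a complex linear isometry $\gamma:H^2(X,\mathbb C)\to H^2(X',\mathbb C)$ such that $\gamma\circ\mathcal P_X$ and $\mathcal P_{X'}\circ\phi$ have the same 2-jet at the origin. Then $X\cong X'$.*

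**Corollary C.** *The moduli space of I-surfaces with ample canonical bundle embeds as a Zariski open subset of the normalization of the closure of its period image.*

We do not claim that the period map itself is injective at every point.

**Method.** In §2 we express a second-order invariant of the periods as $\sum c_p\,dt_p^3$, where the $t_p$ are the critical values of a pencil. In §§3–6 we recover the critical points from this cubic form, and the surface from the critical points. In §7 we pass from variations of Hodge structure to individual Hodge structures, following the principle of [CDT] and [V].

Higher-order invariants were used for a Torelli problem by Voisin [V], and rank-one tensors by Shepherd-Barron [SB]. Our cubic is analogous to those of Bryant–Griffiths [BG] and Donagi–Markman [DM]. The spaces $L_n$ below are modelled on Donagi's symmetrizers.

## 2. The cubic form

Let $\mathcal X\to Y$ be a smooth projective family of surfaces over a complex manifold. We work locally on $Y$, trivialize the local system $H^2$, and write $\langle\,,\rangle$ for the cup product. A relative holomorphic 2-form $\omega$ gives a holomorphic map $Y\to H^2$, also denoted $\omega$.

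Griffiths transversality gives $\langle\partial_u\omega,\omega'\rangle=0$. Hence
$$G(\omega\omega')(u,v):=-\tfrac1{4\pi^2}\langle\partial_u\omega,\partial_v\omega'\rangle=\tfrac1{4\pi^2}\langle\partial_u\partial_v\omega,\omega'\rangle$$
defines at each point a linear map $G:\operatorname{Sym}^2H^0(K_{X_y})\to\operatorname{Sym}^2T_y^*Y$.

Fix two relative forms $\omega_0,\omega_1$ and put $\Pi=(\omega_0,\omega_1)$. Give $H^2\oplus H^2$ the symplectic form $\Omega(a,b)=\langle a_0,b_1\rangle-\langle a_1,b_0\rangle$. The symmetry of $G$ says that $\Omega(\partial_u\Pi,\partial_v\Pi)=0$. Differentiating this identity shows that
$$C(u,v,w):=\tfrac1{4\pi^2}\,\Omega(\partial_u\partial_v\Pi,\partial_w\Pi)$$
is a symmetric tensor. It depends only on the 2-jet of $\Pi$ and commutes with base change.

Put $t=\omega_1/\omega_0$. We call the pencil *Morse* if, after blowing up simple base points (which form disjoint sections of the family), $t$ is a morphism to $\mathbb P^1$ with the following properties on each surface: its critical points are nondegenerate, and $\infty$ is a regular value.

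Let $Z$ be the set of critical points. Each $p\in Z$ has a critical value $t_p$, which is a holomorphic function on $Y$. In local coordinates set
$$\operatorname{Hess}t=\det(\partial^2t/\partial\xi_i\partial\xi_j)\,(d\xi_1\wedge d\xi_2)^{\otimes2}.$$
At $p$ this is a well-defined nonzero element of the fibre of $K^{\otimes2}$.

**Proposition 2.1.** *For a Morse pencil,*
$$G(\omega\omega')=\sum_{p\in Z}\frac{\omega\omega'}{\operatorname{Hess}t}(p)\,dt_p^2,\qquad C=\sum_{p\in Z}c_p\,dt_p^3,\qquad c_p=\frac{\omega_0^2}{\operatorname{Hess}t}(p).$$

*Proof.* All these tensors are symmetric, so we may take $Y$ to be a disc with coordinate $s$. We work on the blow-up, which changes none of the pairings.

Near $p$, the Morse lemma with parameters gives coordinates with $t=t_p(s)+\xi_1^2+\xi_2^2$. Put $\tau=dt_p/ds$ and $r=|\xi_1|^2+|\xi_2|^2$. Choose a smooth function $\rho(r)$ equal to $0$ near $0$ and to $1$ for $r\ge\varepsilon$. Define
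$$v=\partial_s+v_1\partial_{\xi_1}+v_2\partial_{\xi_2},\qquad v_i=-\frac{\tau\rho\,\bar\xi_i}{2r}.$$
Then $v(t)=\tau(1-\rho)$.

Away from the critical points $(s,t)$ is a submersion. A partition of unity therefore gives a global smooth $(1,0)$-lift $v$ of $\partial_s$ that has the above form on the balls $r\le\varepsilon$ and annihilates $t$ outside them. The Lie derivative along $v$, denoted by a dot, acts on relative forms and induces $\partial_s$ on cohomology.

Outside the balls, $\dot\omega$ and $\dot\omega'$ are locally divisible by the differential of a coordinate on $\mathbb P^1$, so $\dot\omega\wedge\dot\omega'=0$. In a ball, write $\omega=g\,d\xi_1\wedge d\xi_2$ and $\omega'=g'\,d\xi_1\wedge d\xi_2$. The form $\dot\omega$ has no $(0,2)$-part, and its $(1,1)$-part is $g(\bar\partial v_1\wedge d\xi_2+d\xi_1\wedge\bar\partial v_2)$. Thus
$$\dot\omega\wedge\dot\omega'=-2gg'\,\bar\partial v_1\wedge\bar\partial v_2\wedge d\xi_1\wedge d\xi_2=-2gg'\tau^2\,\frac{\rho\rho_r}{r}\,d\mathrm{vol}.\tag{2.1}$$
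The radial volume element is $\pi^2r\,dr$, and $gg'$ has the mean value property. So (2.1) integrates to $-\pi^2gg'(p)\tau^2$. The Hessian determinant is $4$, which gives the formula for $G$.

For $C$, differentiate $\omega_0\wedge\omega_0=0$ to get $\omega_0\wedge\dot\omega_0=0$ and $\ddot\omega_0\wedge\omega_0=-\dot\omega_0\wedge\dot\omega_0$. Since $\omega_1=t\omega_0$, it follows that
$$\ddot\omega_0\wedge\dot\omega_1-\ddot\omega_1\wedge\dot\omega_0=-3\,\dot t\;\dot\omega_0\wedge\dot\omega_0 .$$
This vanishes outside the balls. By (2.1) with $\omega=\omega'=\omega_0$, its integral over the ball at $p$ is
$$6\pi^2g(p)^2\tau^3\int_0^1(1-\rho)\rho\,d\rho=\pi^2g(p)^2\tau^3=4\pi^2c_p\tau^3.\qquad\square$$

### The cubic datum when $p_g=2$

Let $X$ be a smooth $X_{10}\subset\mathbb P(1,1,2,5)$ or $X_{4,6}\subset\mathbb P(1,1,2,2,3)$ that avoids the singular locus of the ambient space $\mathbb P$. Then $K_X=\mathcal O(1)$ and $H^1(\mathcal O_X(n))=0$ for all $n$. Let $A_n=H^0(\mathcal O_X(n))$, and let $w_i$ be the weights. The Euler and conormal sequences give
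$$H^0(\Omega^1_X(n))=\ker\Big(\bigoplus_iA_{n-w_i}\to A_n\Big)\qquad(n\le3).\tag{2.2}$$

For $n=1$, Serre duality gives $H^2(T_X)=0$. So $\operatorname{Def}(X)$ is smooth of dimension $30-2K^2$. Similarly $H^1(T_{\mathbb P}|_X)=H^1(\Omega^1_{\mathbb P}(1)|_X)^*=0$, so varying the equations gives all deformations.

A *frame* is a basis $\omega_0,\omega_1$ of $H^0(K_X)$. Take for $Y$ the bundle of frames over $\operatorname{Def}(X)$. The tangent vector that rescales the frame lies in the kernel of $C$, because $\Pi^*\Omega=0$. Let $W$ be the tangent space modulo this vector, so that
$$\dim W=33-2K^2.$$

Let $P_n$ denote the polynomials of degree $\le n$ in one variable. Changes of frame give a subspace $\mathfrak{pgl}_2\subset W$. We identify it with $P_2$ by letting $q$ correspond to the vector field $q(t)\partial_t$. We call $(W,P_2,C)$ the *cubic datum* of the framed surface. Isomorphisms of cubic data are required to be the identity on $P_2$. For a Morse pencil we have $dt_p(q)=q(t_p)$.

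## 3. Linear algebra

A *model* of $(W,P_2,C)$ consists of a finite-dimensional commutative algebra $\mathcal O$, an element $t\in\mathcal O$, a linear form $\lambda$ on $\mathcal O$, and a linear embedding $W\subset\mathcal O$, such that:

* the pairing $\lambda(ab)$ is nondegenerate;
* each $q\in P_2$ is sent to $q(t)$;
* $C(u,v,w)=\lambda(uvw)$.

Orthogonality always refers to $\lambda(ab)$, and a product of subspaces means the span of the products. Put
$$W_n=P_nW,\qquad L_n=\{a\in\mathcal O:P_na\subset W\}.$$
Thus $L_0=W$ and $1\in L_2$. For every subspace $E\subset\mathcal O$,
$$\dim P_1E+\dim\{a\in E:ta\in E\}=2\dim E.\tag{3.1}$$

Suppose $\mathcal O$ and $\mathcal O'$ are two models of the same datum. In $\mathcal O\times\mathcal O'$ put $\hat t=(t,t')$ and $\hat\lambda(a,a')=\lambda(a)-\lambda'(a')$. Let $\hat W$ be the diagonal copy of $W$, and define $\hat W_n$ and $\hat L_n$ as above. Let $U_n$ be the kernel of $\hat W_n\to\mathcal O'$, regarded as a subspace of $\mathcal O$.

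**Lemma 3.1.** *Assume $\dim L_1=\dim L_1'$.*

*(a) $\hat\lambda(\hat W_1\hat W_1)=0$ and $\hat\lambda(\hat W_{m+n}\hat L_m\hat L_n)=0$.*

*(b) $U_1\perp W_1$. Moreover $U_1M\perp W$ for some subspace $M\subset L_1$ of codimension $\dim U_1$.*

*(c) If $U_1=0$, then $\hat L_n$ projects bijectively onto $L_n$ and onto $L_n'$ for all $n$. Moreover $U_{m+n}\perp L_mL_n$, and likewise with the two models exchanged.*

*Proof.* (a) Both products lie in $\hat W\hat W\hat W$, on which $\hat\lambda$ vanishes.

(b) By (3.1), $\dim U_1=\dim\hat W_1-\dim W_1'=\dim L_1'-\dim\hat L_1$. Take for $M$ the image of $\hat L_1$, which injects into $L_1$, and apply (a).

(c) The same count gives the claim for $n=1$. Let $a\in L_n$. For $i<n$ we have $t^ia\in L_1$, so $\hat t$ times the diagonal lift of $t^ia$ is the diagonal lift of $t^{i+1}a$. Hence the lift of $a$ lies in $\hat L_n$. The same argument applies to $L_n'$. Now apply (a). $\square$

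Next let $Z$ be a set with $N\ge 2$ elements. For a subspace $E\subset\mathbb C^Z$ and a subset $Q\subset Z$, put $d_E(Q)=\dim E|_Q$. Call $E\neq0$ *homogeneous* if $d_E$ is invariant under a doubly transitive permutation group of $Z$.

If $Z$ and $E$ vary algebraically over an irreducible base and the monodromy on $Z$ is doubly transitive, then $E$ is homogeneous at a general point. Indeed, the finitely many ranks $d_E(Q)$ are generically constant on the Galois cover.

We use the following generalization of Kruskal's theorem.

**Theorem (Lovitz–Petrov [LP, Theorem 2]).** *Let $x_{p,1}\otimes x_{p,2}\otimes x_{p,3}$, for $p\in Z$, be nonzero product tensors. Let $d_j(Q)$ be the dimension of the span of $\{x_{p,j}:p\in Q\}$. Suppose that $2|Q|\le\sum_j(d_j(Q)-1)+1$ whenever $|Q|\ge2$. Then every expression of their sum as a sum of at most $N$ nonzero product tensors has the same terms, up to order.*

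**Lemma 3.2.** *Let $E$ be homogeneous of dimension $e$, and let $Q\ne\emptyset$.*

*(a) $d_E(Q)\ge e|Q|/N$ and $d_E(Q)-1\ge(e-1)(|Q|-1)/(N-1)$.*

*(b) If $e>N/2$, then $EE=\mathbb C^Z$.*

*(c) For $j=1,2,3$, let $V_j\to\mathbb C^Z$ be a linear map whose image contains a homogeneous subspace of dimension $e_j$. Assume $e_1+e_2+e_3\ge2N+2$, and let all $c_p\ne0$. Then $\sum c_pu_pv_pw_p$ is the only decomposition of this trilinear form on $V_1\times V_2\times V_3$ into at most $N$ products.*

*Proof.* (a) Choose $p\in Q$ and a set $I\ni p$ such that $E\to\mathbb C^I$ is bijective. For each element $g$ of the group, $d_E(Q)=d_E(gQ)\ge|gQ\cap I|$. Averaging over the group gives the first inequality. Averaging over the stabilizer of $p$ gives the second.

(b) Suppose a linear form with nonempty support $Q$ kills $EE$. Then $E|_Q$ is isotropic for a nondegenerate form on $\mathbb C^Q$. So $d_E(Q)\le|Q|/2$, contradicting (a).

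(c) By (a), $\sum_j(d_j(Q)-1)>2(|Q|-1)$ when $|Q|\ge2$. Apply the theorem of Lovitz and Petrov. $\square$

## 4. I-surfaces

Let $S=\mathbb C[x_0,x_1,y]$ with weights $1,1,2$. By [H2], an I-surface with ample canonical bundle has an equation
$$z^2=f,\qquad f=y^5+a_4y^3+a_6y^2+a_8y+a_{10},$$
where $a_i$ is a binary form of degree $i$ and the curve $D=\{f=0\}\subset\mathbb P(1,1,2)$ is smooth.

We dehomogenize by $x_0=1$, $x_1=t$, and use the frame $\omega_0=dt\wedge dy/z$, $\omega_1=t\omega_0$. A substitution $g\in GL_2$ in the $x_i$ changes the frame by $\det(g)g$, so every frame arises in this way. Assume that $\infty$ is a regular value of $t$, that is, $f(0,1,y)$ has distinct roots.

The critical scheme $Z=\{f=f_y=0\}$ has length 40 and may be nonreduced. Let $B_d$ be the image of $S_d$ in $\mathcal O_Z$. Since $f,f_y,x_0$ is a regular sequence, $B_d\cong(S/(f,f_y))_d$. The Hilbert series of this complete intersection gives:

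| $d$ | 0 | 1 | 2 | 3 | 4 | 9 | 10 | 11 | 12 | 14 | $\ge15$ |
|---|---|---|---|---|---|---|---|---|---|---|---|
| $\dim B_d$ | 1 | 2 | 4 | 6 | 9 | 28 | 31 | 34 | 36 | 39 | 40 |

It also gives $\dim B_d+\dim B_{14-d}=40$.

Since $D$ is smooth, $h=f_t$ is a unit in $\mathcal O_Z$, and $y$ is a local coordinate on $D$ at each point of $Z$. Taking residues on $D$, define
$$\lambda(g)=-2\sum_{p\in Z}\operatorname{Res}_p\frac{g\,dy}{f_y}.$$
The pairing $\lambda(ab)$ on $\mathcal O_Z$ is nondegenerate.

**Lemma 4.1.** *The triple $(\mathcal O_Z,t,\lambda)$ is a model of the cubic datum, with $W=h^{-1}B_{10}$. Moreover:*

*(a) $W_n=h^{-1}B_{10+n}=B_{4-n}^\perp$. In particular $W_5=\mathcal O_Z$.*

*(b) $L_1=h^{-1}B_9$, and $P_nL_n=W$ for $n\le4$.*

*(c) $L_2L_4=\mathcal O_Z$, and hence $WW=\mathcal O_Z$.*

*Proof.* The variations $u$ of the normal form $f$ make up a 32-dimensional space. It surjects onto $W$, and the kernel is spanned by $x_0f_{x_0}+x_1f_{x_1}=10f-2yf_y$. The map $u\mapsto-u/h\in\mathcal O_Z$ has the same kernel, and its image is $h^{-1}B_{10}$. This embeds $W$ in $\mathcal O_Z$.

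For general $f$ the scheme $Z$ is reduced: vary $a_{10}$ and apply Bertini's theorem on the curve $f_y=0$. The pencil is then Morse, and $dt_p(u)=-u(p)/h(p)$. In the local coordinates $z,y$ we have $\omega_0=2\,dz\wedge dy/f_t$, and the Hessian determinant of $t$ at $p$ is $-2f_{yy}/f_t^2$. Hence $c_p=-2/f_{yy}(p)$, and Proposition 2.1 gives
$$C(u,v,w)=\lambda(-uvw/h^3).$$
Both sides are continuous in $f$, the right side being a contour integral. So the identity holds for all $f$ under consideration.

An element $q\in P_2$ is represented by $u=\sum a_{ij}x_jf_{x_i}$, with constants $a_{ij}$ independent of $f$. On $Z$ we have $f_{x_1}=h$ and $f_{x_0}=-th$. Thus $-u/h$ is a quadratic polynomial in $t$ independent of $f$, and by the Morse case it is $q(t)$. So we have a model.

(a) For $g\in S_{14}$, the form $g\,dy/(hf_y)=-g\,dt/f_y^2$ on $D$ has poles only on $Z$, because over $t=\infty$ it is $O(t^{-2})\,dt$. The residue theorem gives $\lambda(h^{-1}B_{14})=0$. Comparing dimensions,
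$$(h^{-1}B_d)^\perp=B_{14-d}.\tag{4.1}$$
The ring $S/(f,f_y)$ is generated as a $\mathbb C[x_0,x_1]$-module by $1,y,y^2,y^3$. So $P_nB_d=B_{d+n}$ for $d\ge6$, and (a) follows.

(b) Clearly $L_n\supset h^{-1}B_{10-n}$, which gives $P_nL_n=W$ for $n\le4$. By (3.1), $\dim L_1=62-34=28$, so $L_1=h^{-1}B_9$.

(c) The space $L_2L_4$ contains $h^{-2}B_8B_6=h^{-2}B_{14}$, whose orthogonal is $\mathbb Ch$ by (4.1). Since $1\in L_2$, it also contains $h^{-1}y^3$. So it suffices to show that $\lambda(y^3)\ne0$.

Let $\eta_1,\dots,\eta_5$ be the roots of $\varphi(y)=f(0,1,y)$. The poles of $y^3dy/f_y$ outside $Z$ lie over $t=\infty$, and the residues there sum to $-2\sum\eta_j^4/\varphi'(\eta_j)=-2$. Hence $\lambda(y^3)=-4$. $\square$

**Proposition 4.2.** *Two framed I-surfaces as above with isomorphic cubic data are isomorphic.*

*Proof.* We apply Lemma 3.1 to the two models.

*Step 1: $U_1=0$.* We have $U_1\subset W_1^\perp=B_3$, so $\dim U_1\le6$. Suppose $0\ne c\in U_1$. Then $cM\subset W^\perp=B_4$, and therefore
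$$\dim cB_9=\dim cL_1\le9+6=15.$$
On the other hand, $B_{12}/cB_9$ is a quotient of $S_{12}/cS_9$, which has dimension $49-30=19$. So $\dim cB_9\ge36-19=17$, a contradiction.

*Step 2: the critical schemes are isomorphic.* By Lemmas 3.1(c) and 4.1(c), $\Gamma=\hat W_6$ injects into both $\mathcal O_Z$ and $\mathcal O_{Z'}$. Its subspace $\hat W_5$ already surjects onto both. So $\Gamma=\hat W_5$ is stable under $\hat t$, and it is the graph of a linear bijection $\theta:\mathcal O_Z\to\mathcal O_{Z'}$.

By Lemmas 3.1(c) and 4.1(b), $\hat W=P_2\hat L_2=P_4\hat L_4$. Hence $\Gamma=\mathbb C[\hat t]\hat L_2=\mathbb C[\hat t]\hat L_4$, and
$$\hat\lambda(\Gamma\Gamma\Gamma)=\hat\lambda(\hat W_6\hat L_2\hat L_4)=0.$$
Since $1\in\Gamma$, we obtain $\Gamma\subset\Gamma\Gamma\subset\Gamma^\perp$. Both ends have dimension 40, so $\Gamma$ is a subalgebra. Thus $\theta$ is an algebra isomorphism preserving $t$, $W$ and $\lambda$.

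*Step 3: the surfaces are isomorphic.* The map $\theta$ preserves $W_2^\perp=B_2=\langle1,t,t^2,y\rangle$. Hence $\theta(y)=\alpha y+q(t)$ with $\alpha\ne0$ and $q\in P_2$. The corresponding graded automorphism of $S$ carries the ideal $(f,f_y)$ to $(f',f'_y)$.

In degree 8 these ideals are spanned by $f_y$ and $f'_y$. Neither has a $y^3$ term, so $q=0$. After rescaling $y$ and $z$ we may assume that the two ideals are equal. Then $f_y=f'_y$, so $f'-f=a'_{10}-a_{10}$.

The elements of the ideal that have degree 10 and $y$-degree at most 3 are the scalar multiples of
$$5f-yf_y=2a_4y^3+3a_6y^2+4a_8y+5a_{10}.$$
So either $f=f'$, or $f=y^5+a_{10}$ and $f'=y^5+\beta a_{10}$ with $\beta\neq0$. In both cases $X\cong X'$. $\square$

*Proof of Theorem B.* Choose a frame of $X$ such that $\infty$ is a regular value both for it and for its image under $\gamma$. A local frame of the tautological bundle on the Grassmannian trivializes both frame bundles. It thereby lifts $\phi$ to a $GL_2$-equivariant isomorphism, under which $\gamma\Pi$ and $\Pi'$ have the same 2-jet at the chosen frame. So the cubic data are isomorphic, and Proposition 4.2 applies. $\square$

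**Remark 4.3 (first order is not enough).** The 1-jet of the period map is a pair of maps $m_0,m_1:H^1(T_X)\to H^{1,1}_{\rm prim}$ between spaces of dimension 28. In the Jacobian ring $R$ of $f$, they are the multiplications $x_i:R_{10}\to R_{11}$.

If $f\equiv y^5+x_0^{10}+x_0^5x_1y^2 \pmod{x_1^2}$, then $(R/x_1R)_{11}=0$. So $m_1$ is invertible for general $f$. The operator $m_0m_1^{-1}$ is self-adjoint, so its Jordan form determines it up to complex orthogonal conjugacy. Allowing changes of frame, general 1-jets therefore depend on at most $28-3=25$ parameters, while the surfaces depend on 28.

## 5. H-surfaces

A general H-surface is given by $F_4=F_6=0$ in variables $x_0,x_1,y_1,y_2,z$ of weights $1,1,2,2,3$, where
$$F_4\equiv y_1y_2,\qquad F_6\equiv z^2+y_1^3+y_2^3\pmod{(x_0,x_1)}.$$
Let $\mathcal F$ be the affine space of such pairs. The canonical pencil $t=x_1/x_0$ has two simple base points $b_1,b_2$.

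**Lemma 5.1.** *For general $F\in\mathcal F$ the pencil is Morse, and the monodromy on $Z$ is doubly transitive.*

*Proof.* The coefficients of $1,y_1,y_2,z$ in $F_4$ and $F_6$ are arbitrary binary forms of positive degree. Hence the fibrewise 1-jets of $(F_4,F_6)$ at two non-base points of different fibres can be prescribed independently.

A point is critical when both values vanish and the $2\times3$ matrix of fibrewise derivatives has rank at most 1. This condition defines a reduced irreducible subvariety of codimension 4 in the space of 1-jets. So the incidence scheme of pairs (equations, critical point) is a variety of dimension $\dim\mathcal F$. By generic smoothness the general critical scheme is finite and reduced, and by a dimension count it avoids $t=\infty$. Likewise, the incidence variety for two critical points in different fibres is irreducible.

It remains to see that the critical values are distinct for general $F$. By irreducibility and semicontinuity, it suffices to exhibit one fibre whose only singularity is a node. Take
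$$y_1y_2-z=z^2+y_1^3+y_2^3+az=0$$
with $a$ general. This curve has a node at the origin and is smooth elsewhere by Bertini's theorem. $\square$

Consider any smooth $X_{4,6}$ as in §2 with a Morse pencil. The section $\sigma=x_0dx_1-x_1dx_0$ of $\Omega_X^1(2)$ has simple zeros, exactly on $Z^+=Z\cup\{b_1,b_2\}$. Since $c_2(\Omega^1_X(2))=34+6K^2=46$, we get $|Z|=44$. If $\mathcal I$ is the ideal of $Z^+$, the Koszul complex of $\sigma$ is
$$0\to\mathcal O(n-5)\to\Omega^1_X(n-3)\to\mathcal I(n)\to0.\tag{5.1}$$

We regard sections of $\mathcal O(n)$ as functions on $Z$ by dividing by $\omega_0^n$, and we put $\lambda(g)=\sum c_pg(p)$. The composite of connecting maps
$$H^0(\mathcal O_{Z^+}(6))\to H^1(\mathcal I(6))\to H^2(K_X)=\mathbb C$$
is, up to a nonzero constant, the sum of the local residues with respect to $\sigma$ [GH, Ch. 5, §4]. Since $\sigma=\omega_0^2dt$, this sum is
$$g\longmapsto\lambda(g)+\epsilon_1(g(b_1))+\epsilon_2(g(b_2)),\tag{5.2}$$
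where $\epsilon_i$ is a nonzero linear form on the fibre of $\mathcal O(6)$ at $b_i$. In particular, (5.2) vanishes on $A_6$.

**Lemma 5.2.** *The map $(dt_p):W\to\mathbb C^Z$ is injective, and its image is orthogonal to $A_4$.*

*Proof.* Represent $w\in W$ by a deformation of the framed surface over a disc, with Kodaira–Spencer class $\kappa$. Choose local holomorphic lifts $v_\alpha$ of the tangent vector. Writing $\mathcal L$ for the Lie derivative, the local sections
$$\omega_0^2\,v_\alpha(t)=\omega_0\,\mathcal L_{v_\alpha}\omega_1-\omega_1\,\mathcal L_{v_\alpha}\omega_0$$
of $\mathcal O(2)$ differ by $\sigma(v_\alpha-v_\beta)$. They define an element $g\in H^0(\mathcal O_{Z^+}(2))$ with $g(b_i)=0$ and $g(p)=dt_p(w)$. Its coboundary in $H^1(\mathcal I(2))$ is $\pm\sigma(\kappa)$.

Now use (5.1) with $n=2$, where $\Omega^1_X(-1)=T_X$. It shows that $g$ maps to zero in $H^2(\mathcal O(-3))$. So (5.2) vanishes on $gA_4$, which is the orthogonality claim.

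If $g=0$, then $\kappa=0$ because $H^1(\mathcal O(-3))=0$. Then $w\in P_2$ is a quadratic polynomial vanishing at all critical values. A nodal canonical curve has arithmetic genus 3 and at most two components, hence at most four nodes. So there are at least 11 critical values, and $w=0$. $\square$

Thus $\mathbb C^Z$ is a model of the cubic datum. Now let $F\in\mathcal F$ be general.

**Lemma 5.3.** *The spaces $A_n$ inject into $\mathbb C^Z$ for $n\le4$. Moreover:*

*(a) $W=A_4^\perp$, $W_1=A_3^\perp$ and $W_2=A_2^\perp$, of dimensions $29$, $35$ and $39$.*

*(b) $W^+:=\{u\in W_1:tu\in W_1\}$ has dimension $31$ and equals $W+A_2$.*

*(c) $\dim L_1=23$, $L_1\perp A_2A_3$, and $P_1L_1=W$.*

*Proof.* The dimensions of $A_0,\dots,A_5$ are $1,2,5,9,15,23$. Since $x_0,x_1$ is a regular sequence, $\dim A_1A_3=13$ and $\dim A_1A_4=21$.

By (2.2), $h^0(\Omega^1_X(2))=1$ and $h^0(\Omega^1_X(3))=6$. So (5.1) gives $h^0(\mathcal I(5))=0$ and $h^0(\mathcal I(6))=4$. The elements of $A_1A_4$ vanish at the base points, so $A_1A_4$ injects into $\mathbb C^Z$. Hence so does $A_n$ for $n\le4$.

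The minors $J_i=\partial(F_4,F_6)/\partial(y_i,z)\in A_5$ vanish on $Z$. Modulo $(x_0,x_1)$ they are $2zy_2$ and $2zy_1$. Therefore
$$A_5=A_1A_4\oplus\langle J_1,J_2\rangle,\qquad H^0(\mathcal I(6))=A_1J_1\oplus A_1J_2.\tag{5.3}$$

By Lemma 5.2 and a dimension count, $W=A_4^\perp$. So $L_1=(P_1A_4)^\perp$ has dimension 23, and it is orthogonal to $A_5$ by (5.3). By (3.1), $\dim W_1=35$, so $W_1=A_3^\perp$. Next, $W^+=(P_1A_3)^\perp$ has dimension 31. By (3.1) again, $\dim W_2=39$, so $W_2=A_2^\perp$.

Formula (5.2) shows that $A_2\subset W^+$. It also shows that an element of $A_2\cap A_4^\perp$ vanishes at $b_1$ and $b_2$, since $y_1^2,y_2^2$ separate these points. So $A_2\cap W=P_2$, and $\dim(W+A_2)=31$.

Finally, let $u\perp P_1L_1$. Then $u=a_0$ and $tu=a_1$ on $Z$, for some $a_0,a_1\in A_5$. So $x_1a_0-x_0a_1\in H^0(\mathcal I(6))$. By (5.3) we can change the $a_i$ by combinations of $J_1,J_2$ so that $x_1a_0=x_0a_1$. Then $a_i=x_ia$ for some $a\in A_4$, and $u\in A_4=W^\perp$. Hence $P_1L_1=W$. $\square$

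**Proposition 5.4.** *Two general framed H-surfaces with isomorphic cubic data are isomorphic.*

*Proof.* By Lemma 5.1, the spaces $A_3$, $L_1$, $W$ and $W^+$ are homogeneous. We apply Lemma 3.1.

*Step 1: $U_1=0$.* Suppose not. Let $Q$ be the union of the supports of the elements of $U_1$, and choose $c\in U_1$ with support $Q$. Since $U_1\subset A_3$, Lemma 3.2(a) gives
$$\dim U_1\le9-d_{A_3}(Z\setminus Q)\le9|Q|/44.$$
We have $cM\perp W$, and $cM\perp A_2$ by Lemma 5.3(c). So $M|_Q$ and $W^+|_Q$ are orthogonal for the nondegenerate form $\lambda(cab)$ on $\mathbb C^Q$. Thus
$$|Q|\ge d_{L_1}(Q)-\dim U_1+d_{W^+}(Q)\ge\frac{23-9+31}{44}|Q|>|Q|,$$
a contradiction.

*Step 2: the common trilinear form extends.* By Step 1 and Lemma 3.1(a), $\hat W_1$ is the graph of an isometry $W_1\to W_1'$. Since $23>22$, Lemma 3.2(b) gives $L_1L_1=\mathbb C^Z$. So $U_2=0$ and $\dim\hat W_2=39$. By (3.1), the space $\hat W^+=\{u\in\hat W_1:\hat tu\in\hat W_1\}$ has dimension 31. It therefore projects bijectively onto $W^+$ and onto $W'^+$.

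Inside $W^+$, the subspace $A_2$ is characterized by the conditions $u\perp W_1$ and $tu\perp W_1$. So it corresponds to $A_2'$, and $\hat W^+=\hat W+\hat A$ with $\hat A\subset A_2\times A_2'$.

Now $\hat\lambda(\hat W\hat A\hat A)=0$, because $W\perp A_4$ in both models. Also $\hat W=P_1\hat L_1$, so $\hat W\hat W\hat W^+\subset\hat L_0\hat L_1\hat W_1$, on which $\hat\lambda$ vanishes. Together these give
$$\hat\lambda(\hat W\hat W^+\hat W^+)=0.$$

*Step 3: the critical sets correspond.* We now have two 44-term decompositions of one trilinear form on $\hat W\times\hat W^+\times\hat W^+$. Since $29+31+31\ge2\cdot44+2$, Lemma 3.2(c) matches their terms. Because $1\in\hat W$, the resulting bijection $Z\to Z'$ preserves the weights $c_p$ and the embedding of $W$, and hence also $t$. By Lemma 5.3(a) it preserves $A_2$ and $A_3$.

*Step 4: the surfaces are isomorphic.* By Step 3 we can choose the generators $y_1,y_2,z$ for $X'$ so that $Z=Z'$ in $\mathbb P(1,1,2,2,3)$. Since $A_4$ injects into $\mathbb C^Z$, we may take $F_4'=F_4$.

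We finish with a Mather–Yau type argument, as in [D]. Consider
$$X_s=\{F_4=(1-s)F_6+sF_6'=0\}.$$
The equations for a critical point are linear in $F_6$, so they hold on $Z$ for every $s$. For $s$ in a Zariski open subset of $\mathbb C$ containing $0$ and $1$, the surface $X_s$ is as in §2 and its pencil is Morse. Its 44 critical points are then exactly $Z$.

So the critical values are independent of $s$. By Lemma 5.2 the Kodaira–Spencer class of this family vanishes identically. Since $h^1(T_{X_s})$ is constant, the family is locally trivial, and $X\cong X'$. $\square$

## 6. The Noether line

We use Horikawa's classification [H1], as summarized in [RR, Theorem 2.5 and §3.3]. The general member of a component in case (N) is a double cover, by the canonical map, of a smooth surface of minimal degree $\Sigma\subset\mathbb P^{p_g-1}$.

Write $H$ for the hyperplane class and put $m=p_g+2$. On $\mathbb F_e$, let $F$ be a fibre and $\Delta$ a section with $\Delta^2=-e$. On $\mathbb P^2$, let $F$ be a line. The branch curve is $D$ in cases (a)–(c) below, and $D\sqcup\Delta$ in case (d). In each case $D$ is general in its linear system. The numbers $N$ and $w$ are defined after the table.

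| | $\Sigma$ | $D$ | $N$ | $w$ | $D^2$ | $2H\cdot D$ |
|---|---|---|---|---|---|---|
| (a) | $\mathbb P^2$ | $8F$ | 56 | 41 | 64 | 16 |
| (b) | $\mathbb P^2$ | $10F$ | 90 | 62 | 100 | 40 |
| (c) | $\mathbb F_e$, with $e\in\{0,1\}$, $e\equiv m \bmod 2$, $m\ge6$ | $6\Delta+(m+3e)F$ | $10m$ | $7m+3$ | $12m$ | $8m-24$ |
| (d) | $\mathbb F_e$, with $e=m/2\ge6$ even | $5(\Delta+eF)$ | $10m$ | $7m+3$ | $25m/2$ | $15m/2-20$ |

Here
$$N=D\cdot(K_\Sigma+D+2F),\qquad w=h^0(\Sigma,D)-1-h^0(\Sigma,-K_\Sigma-2F).$$
In every case
$$3w\ge2N+2,\qquad D^2<2N,\qquad 2H\cdot D<N.\tag{6.1}$$

Call a pencil on $\Sigma$ *admissible* if it is a pencil of lines of $\mathbb P^2$ in cases (a) and (b), or a ruling by lines of $\mathbb P^{p_g-1}$ in cases (c) and (d). Call a pair of canonical forms *special* if it is $(x_0\eta,x_1\eta)$, where $x_0,x_1$ span an admissible pencil and $\eta\neq0$ is a section of the residual line bundle. Special pairs form a manifold on which $GL_2$ acts.

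Let $T\subset H^0(\Sigma,D)$ be the open set of equations $f$ for which the branch curve is smooth.

**Lemma 6.1.** *Fix an admissible pencil, and let $f\in T$ be general.*

*(a) The induced pencil on $X$ is Morse. Its critical points lie over $N$ distinct points where $D$ is tangent to a member of the pencil.*

*(b) The image $E$ of $(dt_p):T_fT\to\mathbb C^Z$ is homogeneous of dimension $w$.*

*(c) The kernel of $G$ is the space of quadrics containing $\Sigma$.*

*Proof.* (a) The system $|D|$ restricts to a complete linear system on each fibre. Having a triple root or two double roots is a condition of codimension 2. So a general $D$ has only simple tangencies, in distinct fibres, and none over $\infty$. These form the ramification divisor of $D\to\mathbb P^1$, whose class is $(K_\Sigma+D+2F)|_D$.

(b) Remove the centre of the pencil in cases (a) and (b), and remove $\Delta$ in case (d). On what remains, $|D-F|$ embeds each fibre. So tangency at two prescribed points in different fibres imposes four independent linear conditions on $f$. The incidence variety for pairs of critical points is therefore irreducible, and the monodromy is doubly transitive.

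Locally $dt_p(u)=-u(p)/f_t(p)$. Hence
$$\dim E=h^0(\mathcal O_D(D))-h^0(\mathcal O_D(-K_\Sigma-2F)).$$
This equals $w$, by $q(\Sigma)=0$ and Kodaira vanishing for the ample divisor $K_\Sigma+D+2F$.

(c) By Lemma 3.2(b), the forms $dt_p^2$ are linearly independent. By Proposition 2.1, $\ker G$ consists of the quadrics through the $N$ points of tangency. Such a quadric contains the irreducible curve $D$, by (6.1). It then contains $\Sigma$, because $(2H-D)\cdot F<0$. $\square$

**Proposition 6.2.** *Let $\mathcal X,\mathcal X'$ be the families over a ball $Y$ induced by two submersions $Y\to T$. Let $\gamma$ be an isomorphism between their bundles of holomorphic 2-forms. Assume that $\gamma$ preserves $G$, and that it preserves $C$ for every pair of forms after every base change. Then $X_y\cong X'_y$ for general $y$.*

*Proof.* A surface of minimal degree is the intersection of the quadrics containing it. So by Lemma 6.1(c), $\gamma$ identifies the canonical images $\Sigma$ and $\Sigma'$ at general $y$. It therefore preserves special pairs.

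Let $\tilde Y$ be the manifold of triples $(y,\omega_0,\omega_1)$ with $y$ general and $(\omega_0,\omega_1)$ special. At a general point of $\tilde Y$, both pencils are Morse and all the weights $c_p,c_{p'}$ are nonzero. Proposition 2.1 gives
$$\sum_{p\in Z}c_p\,dt_p^3=\sum_{p'\in Z'}c_{p'}\,dt_{p'}^3.$$
By (6.1), Lemma 6.1(b) and Lemma 3.2(c), the terms agree under a bijection $p\mapsto p'$.

Every $dt_p$ and every $dt_{p'}$ takes the value 1 on the vector that generates $t\mapsto t+s$. So $c_p=c_{p'}$ and $dt_p=dt_{p'}$. Now compare the two formulas for $G(\omega_0\omega)$. Since the $dt_p^2$ are linearly independent,
$$(\omega/\omega_0)(p)=(\gamma\omega/\gamma\omega_0)(p')\qquad\text{for all }\omega\in H^0(K_{X_y}).$$
Thus $p$ and $p'$ lie over the same point of $\Sigma$.

The curves $D$ and $D'$ are irreducible and linearly equivalent, and they are tangent to each other at $N$ distinct points. Since $D^2<2N$, they coincide. So the two double covers have the same branch curve and are isomorphic. $\square$

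## 7. Proof of Theorem A

In each case let $T$ be the smooth irreducible variety of equations used above: the smooth normal forms of §4, the smooth members of $\mathcal F$, or the space $T$ of §6. The map $T\to\mathcal M$ is dominant.

**Proposition 7.1.** *Let $Y$ be a connected complex manifold with two submersions to $T$. If the two induced variations of Hodge structure on $H^2(\,\cdot\,,\mathbb Q)$ are isomorphic, then the two maps $Y\to\mathcal M$ coincide.*

*Proof.* Since $\mathcal M$ is separated, we may shrink $Y$ to a ball on which both surfaces are general. Let $\gamma$ be the isomorphism, and write $\langle\gamma a,\gamma b\rangle=\langle\psi a,b\rangle$. Then $\psi$ is a flat, invertible, self-adjoint endomorphism of Hodge structures. Hence
$$G(\psi\omega\cdot\omega'-\omega\cdot\psi\omega')=0.$$

Every element of $\ker G$ vanishes in $H^0(2K)$. In case (N) this is Lemma 6.1(c). In cases (I) and (H), $G$ is injective, because $G(\omega_i\omega_j)(u,v)=\lambda(t^{i+j}uv)$ and $WW=\mathcal O_Z$.

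Take $\omega'$ to be an eigenvector of $\psi$ in $H^{2,0}$, with eigenvalue $\alpha$. Then $(\psi\omega-\alpha\omega)\,\omega'=0$ in $H^0(2K)$ for every $\omega$, so $\psi=\alpha$ on $H^{2,0}$. Since $\psi$ is flat, $\alpha$ is constant, and $\psi=\alpha$ on all derivatives of sections of $H^{2,0}$. Consequently $\alpha^{-1/2}\gamma$ preserves $G$ and $C$, also after base change.

In case (N), apply Proposition 6.2.

In cases (I) and (H), use $\alpha^{-1/2}\gamma$ to identify the two frame bundles over $Y$. The tangent space of this bundle at a general point surjects onto both $W$ and $W'$. Since $WW=\mathcal O_Z$, the form $C$ has zero kernel on $W$, and likewise on $W'$. So both spaces are the quotient of the tangent space by the kernel of the common cubic form. The cubic data are therefore isomorphic, and Proposition 4.2 or 5.4 applies. $\square$

*Proof of Theorem A.* By the Fischer–Grauert theorem, a local period map is locally constant along the fibres of the map to $\mathcal M$. So the rank of the period map of any family is at most the dimension of its image in $\mathcal M$.

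For the family over $T$, the generic rank equals $\dim\mathcal M$. Indeed, near a general point the local period map $\mathcal P$ has constant rank. So $\{(b,b'):\mathcal P(b)=\mathcal P(b')\}$ is a manifold with two submersions to $T$. By Proposition 7.1, the local fibres of $\mathcal P$ map to points of $\mathcal M$.

Put $T_0=T$. The surfaces of $\mathcal M$ outside the image of $T$ occur in finitely many smooth projective families over smooth varieties $T_1,\dots,T_k$, whose images in $\mathcal M$ have smaller dimension.

We use the theorem of Cattani, Deligne and Kaplan [CDK]: for a polarized integral variation of Hodge structure on a smooth algebraic variety, the space of integral Hodge classes of bounded norm is an algebraic variety, finite over the base. Apply it to $\operatorname{Hom}(H^2,H^2)$ on $T\times T_i$. After clearing denominators, the triples $(b,b',\gamma)$ with $\gamma:H^2(X_b,\mathbb Q)\to H^2(X_{b'},\mathbb Q)$ a Hodge isomorphism form countably many irreducible algebraic components $Y$. On each $Y$ the two variations are isomorphic.

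Suppose the first map $Y\to\mathcal M$ is dominant. Near a general point of $Y$, either $b$ or $b'$ can be moved within its fibre over $\mathcal M$ without leaving $Y$, since this does not change the periods. So the first projection $Y\to T$ is dominant, and the period map on $Y$ has generic rank $\dim\mathcal M$.

It follows that the second map $Y\to\mathcal M$ is dominant too. Hence $i=0$ and, by the same argument, the second projection $Y\to T$ is dominant. Proposition 7.1 applies on a dense open subset of $Y$. So $X_b\cong X_{b'}$ at every point of $Y$.

To prove (1), remove from $\mathcal M$ the closures of the first images of the remaining components $Y$, together with the closure of the complement of the image of $T$.

For (2), use the primitive lattices instead. Their Hodge isometries extend to $H^2(\,\cdot\,,\mathbb Q)$ by $K_X\mapsto K_{X'}$, so the argument above applies. These isometries have a fixed norm in $\operatorname{Hom}$, so only finitely many components $Y$ occur. The set removed is then a proper Zariski closed subset. $\square$

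*Proof of Corollary C.* The period map is an immersion on each $\operatorname{Def}(X)$. Indeed, a vector in the kernel of its differential lifts to a vector killed by $d\Pi$. That lift lies in the kernel of $C$, so it is zero in $W$ by Lemma 4.1(c).

By [BBT], the closure of the period image is a quasi-projective variety and the period map to it is algebraic. The moduli space in question is normal, since each $\operatorname{Def}(X)$ is smooth. Its map to the normalization of this closure is quasi-finite, and it is birational by Theorem A(2). By Zariski's main theorem it is an open immersion. $\square$
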